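\documentclass[10pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newcommand{\pg}[1]{\par\medskip\refstepcounter{subsection}\noindent
  \textbf{\thesubsection.\ #1}\ }
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\pr}{pr}
\newcommand{\AAA}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\oc}{\mathcal{O}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\ec}{\mathcal{E}}
\newcommand{\fc}{\mathcal{F}}
\newcommand{\lc}{\mathcal{L}}
\newcommand{\pc}{\mathcal{P}}
\newcommand{\rc}{\mathcal{R}}
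\newcommand{\xc}{\mathcal{X}}
\newcommand{\ago}{\mathfrak{a}}
\newcommand{\cgo}{\mathfrak{c}}
\newcommand{\ggo}{\mathfrak{g}}
\newcommand{\hgo}{\mathfrak{h}}
\newcommand{\mgo}{\mathfrak{m}}
\newcommand{\rgo}{\mathfrak{r}}
\newcommand{\sgo}{\mathfrak{s}}
\newcommand{\tgo}{\mathfrak{t}}
\newcommand{\zgo}{\mathfrak{z}}
\newcommand{\Gc}{\widehat{G}}
\newcommand{\Hc}{\widehat{H}}
\newcommand{\Lc}{\widehat{L}}
\newcommand{\Mc}{\widehat{M}}
\newcommand{\Tc}{\widehat{T}}
\newcommand{\JJ}{\mathbf{J}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sep}{\mathrm{sep}}
\newcommand{\der}{\mathrm{der}}

\title{The weighted fundamental lemma by Poisson summation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof of the theorem of Chaudouard and Laumon, that is,
Arthur's weighted fundamental lemma for the Lie algebras of split groups in
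equal characteristic. We deduce it from the ordinary fundamental lemma by
Poisson summation on the projective line. The deduction uses neither the
Hitchin fibration nor perverse sheaves.
\end{abstract}

\tableofcontents

\section{Introduction}

\pg{} Arthur's \emph{weighted fundamental lemma} (\cite{A3}, Conjecture 5.1)
is a family of identities attached to a reductive group $G$ and a Levi
subgroup $M$. For $M=G$ it is the fundamental lemma of Langlands and Shelstad,
proved by Ng\^o \cite{Ngo}. Chaudouard and Laumon \cite{CL1,CL2} proved it for
all $M$, for the Lie algebras of split groups in equal characteristic. We give
a new proof of their theorem, under the same hypotheses. It shows that the
case $M=G$ implies all the others.

\pg{} The proof of Chaudouard and Laumon constructs a truncated Hitchin
fibration, shows that it is proper, bounds the dimensions of strata of its
base, and extends Ng\^o's cohomological theorem beyond the elliptic locus by a
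support theorem. Halleck-Dub\'e \cite{HD} has carried this method over to
quasi-split groups and to the non-standard lemma. Gratien and Pig\'e \cite{GP}
obtain the global identities by the $p$-adic integration method of \cite{GWZ},
in characteristic greater than twice the Coxeter number. They avoid perverse
sheaves, but they need the truncated fibration, its twisted inertia stack and
the duality of Hitchin systems. These two recent works cover more groups than
we do.

None of this geometry appears below. Like \cite{CL2}, we take Ng\^o's work as
given, but we use only the identity between ordinary orbital integrals
(Theorem \ref{thm:ngo}) and not its cohomological refinement. The other results
that we quote are classical, and we use no result of \cite{CL1,CL2}. We bypass
the cohomological theorems of \cite{CL2} and do not reprove them.

\pg{The weighted fundamental lemma. ---} Let $k=\mathbb{F}_q$,
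$K=k((\varepsilon))$ and $\oc=k[[\varepsilon]]$. Let $G$ be a split connected
reductive group over $k$, with split maximal torus $T$, roots $\Phi$ and Weyl
group $W$. \emph{We assume throughout that $|W|$ is prime to $q$.} Let
$M\supset T$ be a Levi subgroup. For a $G$-regular semisimple
$\gamma\in\mgo(K)$, put
$$J_M^G(\gamma)=|D^G(\gamma)|^{1/2}\int_{G_\gamma(K)\backslash G(K)}
\one_{\ggo(\oc)}(\Ad(g^{-1})\gamma)\,v_M^G(g)\,dg .$$
Here $D^G$ is the Weyl discriminant and $v_M^G$ is Arthur's weight
(\S\ref{S:weights}). The measures give volume $1$ to $G(\oc)$ and to the
maximal compact subgroup of the centralizer $G_\gamma(K)$.

Let $H$ be a split reductive group with maximal torus $T$. We write $Z_{\Hc}$
for the centre of its dual group. For $s\in\Tc$, we write $H_s$ for the split
group dual to the connected centralizer of $s$ in $\Hc$. Fix $\kappa\in\Tc$
such that $M'=M_\kappa$ satisfies $Z^0_{\Mc'}=Z^0_{\Mc}$. For a $G$-regular
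semisimple $Y\in\mgo'(K)$, put
$$J^G_{M',M}(Y)=\sum_\gamma\Delta_{M',M}(Y,\gamma)\,J_M^G(\gamma),$$
where $\gamma$ runs over the $M(K)$-conjugacy classes and $\Delta_{M',M}$ is
the transfer factor (\S\ref{S:transfer}). If $H$ has its roots in $\Phi$ and
has $M'$ as a Levi subgroup, the stable integral $S^H_{M'}(Y)$ is defined
recursively by
\begin{equation}\label{eq:defS}
J^H_{M',M'}(Y)=\sum_{s\in Z_{\Mc'}/Z_{\Hc}}
|Z_{\Hc_s}/Z_{\Hc}|^{-1}\,S^{H_s}_{M'}(Y).
\end{equation}
The inverse of an infinite cardinal is taken to be $0$.

\begin{theorem}\label{thm:main}
For every $G$-regular semisimple $Y\in\mgo'(K)$,
$$J^G_{M',M}(Y)=|Z_{\Mc'}/Z_{\Mc}|\sum_{s\in\kappa Z_{\Mc}/Z_{\Gc}}
|Z_{\Gc_s}/Z_{\Gc}|^{-1}\,S^{G_s}_{M'}(Y).$$
\end{theorem}

This is the main theorem of \cite{CL2}, in the form proved in the last section
of that paper. Our starting point is the following.

\begin{theorem}[Ng\^o]\label{thm:ngo}
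Theorem \ref{thm:main} holds when $M=G$. That is,
$J^M_{M',M}(Y)=J^{M'}_{M',M'}(Y)$.
\end{theorem}

This is Th\'eor\`eme 1 of \cite{Ngo}. We quote it with the hypothesis on the
characteristic under which it is stated in the arXiv version and used in
\cite{CL2}. Our deduction imposes no further restriction.

\pg{The inversion formula. ---} Call the difference of the two sides of
Theorem \ref{thm:main} the \emph{defect}. If we translate $Y$ by an integral
central element $z$ of $\mgo$ with generic reduction, all the weights vanish,
and so does the defect. It therefore suffices to show that such a translation
does not change the defect.

We obtain this invariance by Fourier duality. Over $k(t)$, the global weighted
orbital integrals define a function $I$ on a Cartan subalgebra at infinity. We
prove an identity of the shape
$$I(X)=\mathrm{const}\cdot\sum_Y I(Y)\,\psi(-(X,Y)),$$
in which the sum is finite and has the same form for $G$ and for its endoscopic
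groups (Theorem \ref{thm:inversion}). The global defect thus satisfies the same
identity. By induction on the corank of $M$, it vanishes at every $Y$ that does
not come from $\mgo$. For the remaining $Y$ we have $\psi((z,Y))=1$. So the
right-hand side does not change when $X$ is replaced by $X+z$.

\pg{Description of the article. ---} Section \ref{sec:notation} fixes the
notation. Section \ref{sec:formalism} gives a short treatment of the
combinatorics of stabilization. Section \ref{sec:complements} contains two
local computations and two reductions. Section \ref{sec:trace} proves the trace
formula that we need, and Section \ref{sec:inversion} deduces the inversion
formula from it. The induction is carried out in Section \ref{sec:end}.

\pg{Sources. ---} The trace formula for Lie algebras is due to Waldspurger
\cite{W} and Chaudouard \cite{Ch}; see Yu \cite{Yu} for function fields. We
prove the case that we need by a smooth truncation. Our test functions at
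infinity are a variant of those of \cite{W}, Proposition 8.2. The use of
Fourier duality and an uncertainty principle to prove a fundamental lemma goes
back to Waldspurger, to Kazhdan and Varshavsky \cite{KV} and to Beuzart-Plessis
\cite{BP}. The induction on the corank, and the expression of a global defect
as a sum of local ones, are modelled on Arthur's stabilization \cite{A4}. Lemma
\ref{lem:omega} follows Kottwitz (\cite{K1}, \S7). The marking at infinity and
the change of residue field are used in \cite{Ngo} and \cite{CL2}, and the word
``stabilizing'' comes from \cite{CL2}.

\section{Notation}\label{sec:notation}

\pg{Groups. ---}\label{S:groups} We may assume that $G$ is not a torus, so $q$
is odd. By a \emph{group} we mean a split connected reductive $k$-group $H$
with maximal torus $T$, whose roots form a root subsystem $\Phi^H$ of $\Phi$,
with the same coroots as in $G$. It need not be a subgroup of $G$. The symbols
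$\subset$ and $\cap$ between groups refer to their root systems. Thus $H_s$ is
the group with roots $\{\alpha\in\Phi^H:\alpha^\vee(s)=1\}$.

Parabolic and Levi subgroups always contain $T$. For a Levi subgroup $L$ of
$H$, we write $\lc^H(L)$ and $\fc^H(L)$ for the sets of Levi subgroups and of
parabolic subgroups containing $L$, and $\pc^H(L)$ for the set of parabolic
subgroups with Levi factor $L$. We have
\begin{equation}\label{eq:centre}
Z_{\Lc}=Z_{\Hc}\,Z^0_{\Lc}.
\end{equation}

Give $\ago_T=X_*(T)\otimes\mathbb{R}$ a $W$-invariant scalar product. Let
$\ago_H$ be the common kernel of the roots of $H$, and let $\ago_L^H$ be its
orthogonal complement in $\ago_L$. The pointwise stabilizer of a subspace in a
finite reflection group is generated by reflections. Hence the fixed space of
a subgroup $W_1\subset W$ is $\ago_L$ for a unique Levi subgroup $L$ of $G$. We
then have $W_1\subset W^L$, $(\Tc^{W_1})^0=Z^0_{\Lc}$, and
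$W^H\cap W^L=W^{H\cap L}$ for every group $H$.

By averaging, $\dim\tgo^{W_1}=\dim\ago_T^{W_1}$. It follows that
non-proportional roots are linearly independent on $\tgo$, and that no root
outside $M$ vanishes on the centre $\zgo_M=\tgo^{W^M}$ of $\mgo$.

\pg{Stable classes. ---}\label{S:stable} Let
$\chi_H:\hgo\to\cgo_H=\tgo/\!/W^H$ be the characteristic morphism. An element
$X$ of $\tgo$ is \emph{regular} if $\alpha(X)\neq0$ for all $\alpha\in\Phi$.
For a field $E\supset k$, let $\xc_H(E)$ be the set of regular
$X\in\tgo(E^\sep)$ such that $\chi_H(X)\in\cgo_H(E)$.

For such an $X$, the relation $\pi_X(\tau)\tau(X)=X$ defines a homomorphism
$\pi_X:\mathrm{Gal}(E^\sep/E)\to W^H$. Let $W_X$ be its image and let $T_X$ be
the twist of $T$ by $\pi_X$. Neither depends on $H$. The torus $T_X$ is
canonically the centralizer of every $E$-point of the stable class
$\Cc_X^H=\chi_H^{-1}(\chi_H(X))$. Suppose that $W_X\subset W^L$ for a Levi
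subgroup $L$ of $H$. Then the $L(E)$-orbits in $\Cc_X^L(E)$ correspond
bijectively to the $H(E)$-orbits in $\Cc_X^H(E)$, because
$H(E)\to(L\backslash H)(E)$ is onto.

Choose a pinning of $H$ over $k$, with Borel subgroup $B\supset T$, and let
$X_-$ be the sum of the negative simple root vectors. By Kostant's theorem (see
\cite{Ri}, \S3, in positive characteristic), $\chi_H:X_-+\mathfrak{b}\to\cgo_H$
is a trivial torsor under the unipotent radical of $B$. A \emph{Kostant point}
of $\Cc_X^H(E)$ is a point that lies in $X_-+\mathfrak{b}$. For a given pinning
these points are all conjugate. Taking one of them as base point gives the
usual map
$$\inv:\Cc_X^H(E)\to H^1(E,T_X).$$

If the pinning of $H$ extends a pinning of $L$, \emph{a Kostant point $\gamma$
of $L$ is $H(E)$-conjugate to a Kostant point of $H$}. Indeed, we obtain one of
the latter by adding to $\gamma$ the remaining negative simple root vectors.
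These lie in the nilradical $\bar{\mathfrak{n}}$ of a parabolic subgroup
$L\bar N$, and $\gamma+\bar{\mathfrak{n}}(E)$ is a single $\bar N(E)$-orbit.

\pg{Galois cohomology. ---} We use two standard facts (\cite{K1}; see also
\cite{Ngo}, \S1).
\begin{itemize}
\item[(H1)] Let $K$ be a local field and let $X\in\xc_H(K)$. Tate--Nakayama
duality is a perfect pairing $\langle\cdot,\cdot\rangle$ between
$\pi_0(\Tc^{W_X})=H^1(K,X^*(T_X))$ and $H^1(K,T_X)$. The map $\inv$ identifies
the set of $H(K)$-orbits in $\Cc_X^H(K)$ with the annihilator of $Z_{\Hc}$.
\item[(H2)] Let $F$ be a global field with adeles $\AAA$, let $H$ be
semisimple and let $X\in\xc_H(F)$. Take the base point over $F$. The number of
$H(F)$-orbits of $\Cc_X^H(F)$ in the $H(\AAA)$-orbit of a point
$(\gamma_v)\in\Cc_X^H(\AAA)$ is
$$\frac{|\ker^1(F,T_X)|}{|\pi_0(\Tc^{W_X})|}
\sum_{s\in\pi_0(\Tc^{W_X})}\ \prod_v\langle s,\inv\gamma_v\rangle .$$
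\end{itemize}
In equal characteristic they follow from duality for tori (\cite{Mi}, Chapter
I) and from the vanishing of $H^1$ for simply connected groups \cite{BT,H2}.
This vanishing gives the Hasse principle for $H$, since the kernel of
$H_{\mathrm{sc}}\to H$ is a product of groups $\mu_n$.

\pg{Transfer factors. ---}\label{S:transfer} Let $K$ be a local field,
$X\in\xc_H(K)$ and $s\in\Tc^{W_X}$. For $\gamma\in\Cc_X^H(K)$ put
$\Delta_s(\gamma)=\langle s,\inv\gamma\rangle$. As in \cite{Ngo}, we use the
Langlands--Shelstad factor in the form given to it by Kottwitz \cite{K2}: if
$X\in\xc_{M'}(K)$ and $\chi_{M'}(X)=\chi_{M'}(Y)$, then
$\Delta_{M',M}(Y,\cdot)$ equals $\Delta_\kappa$ on $\Cc_X^M(K)$ and is zero
elsewhere. The sign convention for the pairing does not matter, since the
right-hand side of Theorem \ref{thm:main} is the same for $\kappa$ and
$\kappa^{-1}$.

Write $s=\exp(2\pi ix)$ with $x\in X^*(T)\otimes\CC$. Then $\rho_s(w)=wx-x$
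defines a homomorphism from the stabilizer of $s$ in $W^H$ to
$X^*(T)/\mathbb{Z}\Phi^H=X^*(Z_H)$. \emph{Its kernel is $W^{H_s}$.} Indeed, the
stabilizer of $x$ in the affine Weyl group $\mathbb{Z}\Phi^H\rtimes W^H$ is
generated by reflections, as one sees by considering the real part of $x$ and
then its imaginary part.

\begin{lemma}\label{lem:omega}
Let $T_{\mathrm{ad}}=T/Z_H$. There is a character $\omega$ of
$T_{\mathrm{ad}}(K)$ such that
$\Delta_s(\Ad(a)\gamma)=\omega(a)\Delta_s(\gamma)$. It is trivial if
$W_X\subset W^{H_s}$. If $H$ is semisimple and $\rho_s\circ\pi_X$ is ramified,
it is non-trivial on $T_{\mathrm{ad}}(\oc)$.
\end{lemma}

\begin{proof}
Up to sign, $\inv\Ad(a)\gamma-\inv\gamma$ is the image of the coboundary
$\partial a\in H^1(K,Z_H)$. The class of $s$ in $H^1(K,X^*(T_X))$ is
$\tau\mapsto\pi_X(\tau)x-x$. So $\omega(a)$ is given by the cup product of
$\partial a$ with $\rho_s\circ\pi_X\in H^1(K,X^*(Z_H))$. This proves the first
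two assertions. If $H$ is semisimple, $Z_H$ is finite of order prime to $q$,
and $\partial$ maps $T_{\mathrm{ad}}(\oc)$ onto the unramified classes. Under
local duality, these annihilate only the unramified classes (\cite{Mi}, I.2.6).
\end{proof}

Two pinnings are conjugate under $H(k)T_{\mathrm{ad}}(k)$. Hence, \emph{when
$W_X\subset W^{H_s}$, the function $\Delta_s$ does not depend on the pinning
and is compatible with restriction to Levi subgroups}.

\pg{Weights. ---}\label{S:weights} Let $L$ be a Levi subgroup of $H$, let
$P\in\pc^H(L)$, and let $K\supset k$ be a local field. Define
$h_P:H(K)\to\ago_L$ by $\xi(h_P(g))=\log_q|\xi(b)|$, where $\xi\in X^*(P)$,
$b\in P(K)$ and $g\in bH(\oc)$. On a product of local fields, or on the adeles,
$h_P$ is the sum of the local maps. Its restriction to $L$ is written $h_L$.

Let $\Pi(g)$ be the convex hull of the points $-h_P(g)$, $P\in\pc^H(L)$. It
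lies in a translate of $\ago_L^H$, and its volume there is the weight
$v_L^H(g)$. The weight is left invariant under $L$. For $Q=L_QN_Q\in\fc^H(L)$,
put $\ago_Q=\ago_{L_Q}$ and let $\ago_Q^+\subset\ago_Q$ be the open chamber of
$Q$. Let $\Pi^Q(g)$ be the convex hull of the $-h_P(g)$ with $P\subset Q$. It
lies in $-h_Q(g)+\ago_L^{L_Q}$, and we write $v_L^Q(g)$ for its volume. By
\cite{A1}, \S3, \emph{for $x\in\ago_Q^+$, the face of $\Pi(g)$ on which the
scalar product with $x$ is maximal is $\Pi^Q(g)$}.

For $X\in\xc_L(K)$ and $s\in\Tc^{W_X}$ we put
\begin{equation}\label{eq:Js}
J_L^{H,s}(X)=\sum_{\gamma\in\Cc_X^L(K)/L(K)}\Delta_s(\gamma)\,J_L^H(\gamma).
\end{equation}
All the weights in Theorem \ref{thm:main} are volumes in dimension
$\dim\ago_M^G$, which we call the \emph{corank}. So the base of the logarithm
has no effect on that theorem.

\section{Arthur's formalism of stabilization}\label{sec:formalism}

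\pg{Stabilizing functions. ---} Let $(G,M,\kappa)$ be as in Theorem
\ref{thm:main}. Let $\ec$ be the set of groups $H$ such that $H\cap M=M'$, and
put $\ec^+=\ec\cup\lc^G(M)$. For $H\in\ec^+$, the group $M_H=H\cap M$ is a Levi
subgroup of $H$. The space $\ago^H=\ago^H_{M_H}$ is spanned by the projections
$\alpha^\vee_M$ of the coroots of $H$ on $\ago_M=\ago_{M'}$. For
$L\in\lc^G(M)$, put $\ec_L=\{H\in\ec:\ago^H=\ago^L\}$. The sets
$\ec_L\cup\{L\}$ form a partition of $\ec^+$.

\begin{definition}
A function $j:\ec^+\to\CC$ is \emph{stabilizing at $L$} if there is a function
$\sigma$ on $\ec$, supported on $\ec_L$, such that
\begin{equation}\label{eq:stab}
j(H)=\sum_{s\in\kappa Z^0_{\Mc}/Z^0_{\Lc}}\sigma(H_s)
\qquad\text{for all }H\in\ec_L\cup\{L\}.
\end{equation}
It is \emph{stabilizing} if it is stabilizing at every $L\in\lc^G(M)$.
\end{definition}

The sum is finite, because $Z_{\Hc}/Z^0_{\Lc}$ is finite for each $H\in\ec_L$.
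By (\ref{eq:centre}), the coset $\kappa Z^0_{\Mc}$ meets $Z_{\Hc}$ for each
$H\in\ec$. So the equations (\ref{eq:stab}) for $H\in\ec_L$ form a triangular
system, which has exactly one solution $\sigma$. The only condition on $j$ is
the equation for $H=L$. For $L=G$ we write it as $\delta(j)=0$, where
$$\delta(j)=j(G)-\sum_{s\in\kappa Z^0_{\Mc}/Z^0_{\Gc}}\sigma(G_s).$$
The \emph{defect} $\delta(j)$ is a linear form in the restriction of $j$ to
$\ec_G\cup\{G\}$.

For $X\in\xc_{M'}(K)$, let $\JJ(X)$ be the function
$H\mapsto J^{H,\kappa}_{M_H}(X)$ on $\ec^+$. When $H\in\ec$ we have
$\Delta_\kappa=1$, by (H1).

\begin{lemma}
Theorem \ref{thm:main} is equivalent to the identity $\delta(\JJ(X))=0$ for all
$X\in\xc_{M'}(K)$.
\end{lemma}

\begin{proof}
Put $n(H)=|\pi_0(Z_{\Hc})|$. For $H\in\ec_G\cup\{G\}$, the map
$\kappa Z^0_{\Mc}/Z^0_{\Gc}\to\kappa Z_{\Mc_H}/Z_{\Hc}$ is onto by
(\ref{eq:centre}), and its fibres have $n(H)/n(M_H)$ elements. In terms of
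$S^H=\sigma(H)\,n(H)/n(M')$, equation (\ref{eq:stab}) becomes
$$j(H)=|Z_{\Mc'}/Z_{\Mc_H}|\sum_{s\in\kappa Z_{\Mc_H}/Z_{\Hc}}
|Z_{\Hc_s}/Z_{\Hc}|^{-1}S^{H_s}.$$
This is (\ref{eq:defS}) for $H\in\ec_G$, and it is the theorem for $H=G$.
\end{proof}

\pg{Products. ---} Let $H\in\ec^+$ and $L_1,L_2\in\lc^H(M_H)$. If
$\ago^H=\ago^{L_1}\oplus\ago^{L_2}$, let $d^H(L_1,L_2)$ be the volume of the
parallelotope spanned by orthonormal bases of the two summands. Otherwise put
$d^H(L_1,L_2)=0$. Define
$$(j_1*j_2)(H)=\sum_{L_1,L_2\in\lc^H(M_H)}d^H(L_1,L_2)\,j_1(L_1)\,j_2(L_2).$$
A subspace spanned by some of the $\alpha_M^\vee$, $\alpha\in\Phi^H$, equals
$\ago^{L_1}$ for exactly one $L_1\in\lc^H(M_H)$. It follows that this
commutative product is associative.

\begin{proposition}\label{prop:algebra}
A product of stabilizing functions is stabilizing.
\end{proposition}

\begin{proof}
Call $\Psi\subset\Phi$ \emph{free} if the $\beta^\vee_M$, $\beta\in\Psi$, are
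linearly independent, and let $c_\Psi$ be the volume of the parallelotope that
they span. Put $e_\Psi(H)=c_\Psi$ if $\Psi\subset\Phi^H$ and
$|\Psi|=\dim\ago^H$, and put $e_\Psi(H)=0$ otherwise. Then
$e_\Psi*e_{\Psi'}=e_{\Psi\cup\Psi'}$ if the union is disjoint and free, and
$e_\Psi*e_{\Psi'}=0$ otherwise. So it suffices to show that the stabilizing
functions are exactly the linear combinations of the $e_\Psi$.

Let $\ago^L$ be the span of the $\beta_M^\vee$, with $L\in\lc^G(M)$. Then
$e_\Psi$ is supported on $\ec_L\cup\{L\}$. The $\beta^\vee$ define an isogeny
$Z^0_{\Mc}/Z^0_{\Lc}\to(\CC^\times)^\Psi$. Hence the number $N$ of elements of
$\kappa Z^0_{\Mc}/Z^0_{\Lc}$ killed by all the $\beta^\vee$ is finite and
non-zero. For $H\in\ec_L\cup\{L\}$ we have $\sum_se_\Psi(H_s)=Ne_\Psi(H)$. Thus
$e_\Psi$ is stabilizing, with $\sigma=e_\Psi/N$.

A stabilizing function is determined by its restriction to $\ec$. It remains to
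see that the restrictions of the $e_\Psi$ span all functions on $\ec$. For
$H\in\ec$, let $\Psi(H)$ complete a basis of $\Phi^{M'}$ to a basis of
$\Phi^H$. Then $e_{\Psi(H)}(H)\neq0$, and $e_{\Psi(H)}(H_1)\neq0$ with
$H_1\in\ec$ implies $H_1\supset H$. These functions are therefore triangular,
and they span.
\end{proof}

\begin{corollary}\label{cor:leibniz}
Suppose that $M'\neq M\neq G$. If $j_1,\dots,j_n$ are stabilizing at every
$L\neq G$, then
$$\delta(j_1*\dots*j_n)=\sum_i\delta(j_i)\prod_{l\neq i}j_l(M).$$
\end{corollary}

\begin{proof}
Let $\one_G$ be the characteristic function of $\{G\}$. We have
$\delta(\one_G)=1$, $\one_G(M)=0$ and $\one_G*j=j(M)\one_G$. Each $j_i$ is the
sum of $\delta(j_i)\one_G$ and a stabilizing function. Expand the product.
\end{proof}

\section{Complements on weighted orbital integrals}\label{sec:complements}

\pg{Two local computations. ---} Let $Q=LN$ be a parabolic subgroup of $H$, and
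let $\gamma\in\Cc_X^L(K)$. The map $n\mapsto\Ad(n^{-1})\gamma-\gamma$ is an
isomorphism $N\to\mathfrak{n}$, with Jacobian $|D^H(X)/D^L(X)|^{1/2}$. So the
set
$$N_\gamma=\{n\in N(K):\Ad(n^{-1})\gamma\in\hgo(\oc)\}$$
is empty unless $\gamma$ is integral. In that case it is a union of cosets
$nN(\oc)$, it contains $N(\oc)$, and
\begin{equation}\label{eq:Ngamma}
|N_\gamma/N(\oc)|=|D^H(X)/D^L(X)|^{-1/2}.
\end{equation}

\begin{lemma}\label{lem:local}
Let $X\in\xc_{M'}(K)$ be integral.
\begin{enumerate}
\item If $\beta(X)$ is a unit for every root $\beta$ outside $M$, then $\JJ(X)$
is supported on $\{M,M'\}$.
\item If $\beta(X)$ is a unit for every root $\beta$, except possibly for one
pair $\pm\alpha$ outside $M$, then $\JJ(X)$ is stabilizing.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $H\in\ec^+$. Choose $P=M_HN\in\pc^H(M_H)$ and write $g\in mnH(\oc)$. In
case 1, formula (\ref{eq:Ngamma}) forces $n\in N(\oc)$ on the support of the
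integrand. Then $\Pi(g)$ is a point, and the weight is zero unless $H=M_H$.

In case 2, let $\gamma\in\mgo_H(\oc)$ be a Kostant point. Its reduction is
regular semisimple in $\mgo_H$, so its centralizer in $M_H$ is a torus over
$\oc$. By Lang's theorem and Hensel's lemma, the integral points of
$\Cc_X^{M_H}(K)$ form the single orbit of $\gamma$ under $M_H(\oc)$. Hence
$\JJ(X)(H)$ is the mean value of the weight on $N_\gamma$. If $H$ has no
exceptional root, this mean value is $e_\emptyset(H)$.

Suppose that $\alpha$ is an exceptional root of $H$, and choose its sign so
that it is a root of $N$. The group $W_X$ preserves $\{\pm\alpha\}$ and the
roots of $N$, so it fixes $\alpha$. The corresponding root subgroup $u_\alpha$
for the centralizer of $\gamma$ is thus defined over $\oc$. By
(\ref{eq:Ngamma}), $N_\gamma$ is the union of the cosets $u_\alpha(y)N(\oc)$
for $y\in\alpha(X)^{-1}\oc/\oc$. By the Iwasawa decomposition in
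$\mathrm{SL}_2$, the polytope $\Pi(u_\alpha(y))$ is a segment of length
$\max(0,\log_q|y|)\,\|\alpha_M^\vee\|$. Therefore
$\JJ(X)=e_\emptyset+c\,e_{\{\alpha\}}$, where $c$ is the mean value of
$\max(0,\log_q|y|)$ and does not depend on $H$.
\end{proof}

\pg{Local constancy. ---}\label{S:constancy} \emph{The function $\JJ(X)$ is
locally constant in $\chi_{M'}(X)$.} To see this, let $X$ move slightly in
$\mathrm{Lie}(T_X)(K)$. Its image covers a neighbourhood in $\cgo_{M'}(K)$.
Each $\gamma$ in (\ref{eq:Js}) moves in a fixed Cartan subalgebra. Its
invariant does not change, because Kostant points can be chosen continuously.
Finally, the conjugation map from
$(T_X\backslash H)\times\mathrm{Lie}(T_X)$ to $\hgo$ is finite over the regular
semisimple set. So the integrands are supported in a fixed compact set, and
they do not change either.

\pg{The splitting formula. ---} Let $F=k(t)$ and $A=k[t]$. Let $L$ be a Levi
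subgroup of $H$, let $X\in\xc_L(F)$ be integral over $A$, and let
$s\in\Tc^{W_X}$. Fix a Kostant point of $H$ over $F$. For a finite set $V$ of
finite places, define $J^{H,s}_{L,V}(X)$ by (\ref{eq:Js}), with $K$ replaced by
$\prod_{v\in V}F_v$. By the proof of Lemma \ref{lem:local}, it does not depend
on $V$ once $V$ contains the places dividing $D^G(X)$. We denote this value by
$J^{H,s}_{L,A}(X)$.

For $X\in\xc_{M'}(F)$ integral over $A$, we obtain functions $\JJ_V(X)$ and
$\JJ_A(X)$ on $\ec^+$. They satisfy
\begin{equation}\label{eq:splitting}
\JJ_{V_1\sqcup V_2}(X)=\JJ_{V_1}(X)*\JJ_{V_2}(X).
\end{equation}
Indeed, Arthur's splitting formula (\cite{A2}, Corollary 7.4) states that
$$v^H_{M_H}(g_1g_2)=\sum_{L_1,L_2}d^H(L_1,L_2)\,
v^{Q_1}_{M_H}(g_1)\,v^{Q_2}_{M_H}(g_2)$$
for certain $Q_i\in\pc^H(L_i)$ that depend only on $(L_1,L_2)$. If
$g\in lnH(\oc)$ with $l\in L_i$ and $n\in N_{Q_i}$, then
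$v^{Q_i}_{M_H}(g)=v^{L_i}_{M_H}(l)$. Integrating over $n$ by means of
(\ref{eq:Ngamma}) gives (\ref{eq:splitting}).

\pg{Two reductions. ---}

\begin{lemma}\label{lem:der}
Theorem \ref{thm:main} for $G_\der$ implies Theorem \ref{thm:main} for $G$.
\end{lemma}

\begin{proof}
For $H\in\ec_G\cup\{G\}$, the group $H_\der$ has maximal torus
$T_1=T\cap G_\der$, whose dual is $\Tc/Z^0_{\Gc}$. So the equations
(\ref{eq:stab}) are the same for $G$ and for $G_\der$. We have
$\hgo=\zgo_G\oplus\hgo_\der$, and we write $X=Z+X_1$ accordingly. If $Z$ is not
integral, all the integrals vanish. Otherwise, translation by $Z$ identifies
$\Cc^{H_\der}_{X_1}(K)$ with $\Cc^H_X(K)$. It respects integral points, Kostant
points, transfer factors and weights.

Put $C=T/T_1=H/H_\der=T_X/T_{X_1}$. Compatible invariant volume forms on these
groups induce the same form on the two stable classes. Since
$|H(k)|=|H_\der(k)|\,|C(k)|$, our two measures differ by a factor that does not
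depend on $H$.
\end{proof}

\begin{lemma}\label{lem:field}
Let $k_n/k$ be the extension of degree $n$. If Theorem \ref{thm:main} holds for
$(G,M,\kappa)$ over $k_n$ for all large $n$, then it holds over $k$.
\end{lemma}

\begin{proof}
Let $X\in\xc_{M'}(K)$, and let $K_n=k_n((\varepsilon))$ with
$n\equiv1\bmod|W|$. The group $W_X$ is the same over $K_n$ as over $K$.
Restriction to $K_n$ raises the Tate--Nakayama pairing to the power $n$. It
therefore preserves the pairing, since $|W|$ kills $H^1(K,T_X)$. By (H1), we
can use in (\ref{eq:Js}) the same elements $\gamma$ and the same transfer
factors for all these $n$.

Let $\Xi\subset T_X(K)$ be the group of the $\lambda(\varepsilon)$ for
$\lambda\in X_*(T)^{W_X}$. Let $\mathfrak{X}_\gamma$ be the closed subset of
the affine Grassmannian of $H$ on which $\Ad(g^{-1})\gamma$ is integral. Over
$K_n$ we have
\begin{equation}\label{eq:count}
\vol(\Xi\backslash T_X(K_n))\,J^H_{M_H}(\gamma)=|D^H(X)|_K^{n/2}
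\sum_{g\in\Xi\backslash\mathfrak{X}_\gamma(k_n)}v^H_{M_H}(g).
\end{equation}

We claim that $\mathfrak{X}_\gamma(k_n)$ is bounded modulo $\Xi$, uniformly in
$n$. Write $\gamma=\Ad(h)X$ over a finite Galois extension $E$ of $K$. For
$g\in\mathfrak{X}_\gamma(k_n)$, take the Iwasawa decomposition of $h^{-1}g$ over
$EK_n$ for a Borel subgroup. Its unipotent component $u$ is bounded, because
$\Ad(u^{-1})X-X$ is integral. Thus $g=ab$, with $a\in T_X(EK_n)$ and $b$
bounded. For $\tau\in\mathrm{Gal}(EK_n/K_n)$, the element
$a^{-1}\tau(a)=b\tau(b)^{-1}$ is bounded. So the valuation of $a$, a point of
$\ago_T$, is at bounded distance from its $W_X$-average, and hence from
$X_*(T)^{W_X}$. This proves the claim.

There is thus a closed $k$-subvariety $\mathfrak{Y}\subset\mathfrak{X}_\gamma$
of finite type that meets all the orbits in (\ref{eq:count}). The sum in
(\ref{eq:count}) is the sum over $\mathfrak{Y}(k_n)$ of the constructible
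function $v^H_{M_H}(g)/|\{a\in\Xi:ag\in\mathfrak{Y}\}|$. By the rationality of
zeta functions \cite{Dw}, the defect over $K_n$, multiplied by
$\vol(\Xi\backslash T_X(K_n))$, is a finite sum $\sum c_i\lambda_i^n$ with
$\lambda_i\neq0$. If such a sum vanishes for all large $n\equiv1\bmod|W|$, it
vanishes for $n=1$.
\end{proof}

\section{A trace formula on the projective line}\label{sec:trace}

\pg{Statement. ---} From now on $G$ is \emph{semisimple}. Let $\AAA$ be the
adeles of $F=k(t)$, and put $\OO=\prod_v\oc_v$. Let $\prod\psi_v$ be the
character of $\AAA/F$ defined by the residues of $x\,dt$ and a non-trivial
character of $k$. For finite $v$, the conductor of $\psi_v$ is $\oc_v$. The
character $\psi=\psi_\infty$ has conductor $t^{-2}\oc_\infty$ and is trivial on
$A$.

Let $H$ be a semisimple group. Then $\hgo$ is the direct sum of the Lie
algebras $\hgo_i$ of its almost simple factors, and each of these carries a
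non-degenerate invariant symmetric form (\cite{SS}, I.5.3). The
$\tgo\cap\hgo_i$ are absolutely irreducible and pairwise non-isomorphic
$W^H$-modules. So, by rescaling, every non-degenerate $W$-invariant form on
$\tgo$ extends to $\hgo$. We fix such forms $(\cdot,\cdot)$ over $k$, \emph{with
the same restriction to $\tgo$ for all $H$}. Fourier transforms over $F_\infty$
use the kernel $\psi(-(X,Y))$ and the self-dual measure.

Every regular semisimple class in $\hgo(F)$ has a representative $\gamma$ that
is elliptic in a Levi subgroup $L\supset T$. Then $h_L$ maps $H_\gamma(\AAA)$
onto a lattice of $\ago_L$, and its kernel $H_\gamma(\AAA)^1$ is compact modulo
$H_\gamma(F)$. Let $c_0(H_\gamma)$ be the volume of
$H_\gamma(F)\backslash H_\gamma(\AAA)^1$ divided by the covolume of this
lattice. For $f\in C_c^\infty(\hgo(F_\infty))$ with regular semisimple support,
put $f_\AAA=f\otimes\bigotimes_{v\neq\infty}\one_{\hgo(\oc_v)}$ and
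$$\mathcal{I}(f)=\sum_\gamma c_0(H_\gamma)
\int_{H_\gamma(\AAA)\backslash H(\AAA)}
f_\AAA(\Ad(g^{-1})\gamma)\,v_L^H(g)\,dg.$$
The sum runs over such representatives of the $H(F)$-classes. Only finitely
many characteristics contribute. For each of them, the support of $f_\AAA$
meets finitely many $H(\AAA)$-orbits, in compact sets. So the sum is finite by
(H2), and the integrands have compact support.

\begin{theorem}\label{thm:trace}
If $f$ and $\hat f$ both have regular semisimple support, then
$\mathcal{I}(f)=\mathcal{I}(\hat f)$.
\end{theorem}

The rest of the section is the proof of this theorem.

\pg{A smooth truncation. ---} For $\lambda\in X_*(T)$, let
$t^\lambda\in T(\AAA)$ be $\lambda(t)$ at $\infty$ and $1$ elsewhere. By the
theorem of Grothendieck and Harder \cite{H1}, for every group $L$ we have
$$L(\AAA)=\coprod_{\lambda\in X_*(T)/W^L}L(F)\,t^\lambda\,L(\OO).$$
We call $\lambda$ the \emph{type} of an element of this double coset.

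Right multiplication by a compact set changes the type by a bounded amount.
Indeed, let $\lambda$ be dominant, and consider the vector bundle on
$\mathbb{P}^1$ given by a representation of highest weight $\xi$. The largest
degree of a line subbundle is $\xi(\lambda)$. It changes by a bounded amount
under a bounded modification of the bundle.

Let $\Pi_0$ be the convex hull of $W^H\rho^\vee$, where $\rho^\vee$ is half the
sum of the positive coroots of $H$. On a facet of $\Pi_0$ that is not parallel
to a coroot $\alpha^\vee$, the root $\alpha$ has the same sign at all the
vertices, so $|\alpha|\geq1$. Convolve $\one_{\Pi_0}$ with a radial bump
function of integral $1$ and small support. We obtain a $W^H$-invariant
function $\Omega\in C_c^\infty(\ago_T)$ with $\Omega(0)=1$, whose derivative
along $\alpha^\vee$ vanishes where $|\alpha|\leq1/2$. Write $x_Q$ for the
projection of $x$ on $\ago_Q$. Then
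\begin{equation}\label{eq:flat}
\Omega(x)=\Omega(x_Q)\quad\text{if }|\alpha(x)|\leq1/2
\text{ for all roots }\alpha\text{ of }L_Q.
\end{equation}
For $R>0$ and $g\in H(\AAA)$ of type $\lambda$, put
$\Omega_R(g)=\Omega(\lambda/R)$. This function has compact support on
$H(F)\backslash H(\AAA)$.

\begin{lemma}\label{lem:steiner}
Let $\gamma$ be elliptic in $L$ and let $g\in H(\AAA)$. As $R\to\infty$,
$$\int_{H_\gamma(F)\backslash H_\gamma(\AAA)}\Omega_R(ag)\,da
=c_0(H_\gamma)\sum_{Q\in\fc^H(L)}v_L^Q(g)\,R^{\dim\ago_Q}
\int_{\ago_Q^+}\Omega\ +\ o(1).$$
\end{lemma}

\begin{proof}
Let $\pr:\ago_L\to\Pi(g)$ be the nearest point map, and put
$\Theta_R(y)=\Omega((y-\pr y)/R)$. By \S\ref{S:weights}, the set of $y$ such
that $y-\pr y\in\ago_Q^+$ is the orthogonal sum $\Pi^Q(g)+\ago_Q^+$. So, as in
Steiner's formula, $\int_{\ago_L}\Theta_R$ is the sum over $Q$ in the
statement. We shall prove the following for large $R$.
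\begin{itemize}
\item[(a)] The function $\Theta_R$ is smooth, and its derivatives of order $m$
are $O(R^{-m})$.
\item[(b)] For all $a\in H_\gamma(\AAA)$ we have
$\Omega_R(ag)=\Theta_R(h_L(a))$.
\end{itemize}
The support of $\Theta_R$ has diameter $O(R)$. By (a) and Poisson summation,
the sum of $\Theta_R$ over a lattice equals its integral divided by the
covolume, up to $o(1)$. With (b), this gives the lemma.

For each $Q\in\fc^H(L)$, write $g\in N_Q(\AAA)l_QH(\OO)$ with
$l_Q\in L_Q(\AAA)$. The group $H_\gamma(\AAA)$ is compact modulo $H_\gamma(F)$
and the $t^\nu$ with $\nu\in X_*(T)\cap\ago_L$. So there is a constant $C_0$
such that, for all $a$ and $Q$, the element $al_Q$ has a type $\lambda$ in
$L_Q$ with $\|\lambda-h_L(a)\|\leq C_0$. We also require $\Pi(g)$ to lie in the
ball of radius $C_0-1$. Fix $C>C_0\max\|\alpha\|$.

Let $y_0\in\ago_L$. Choose a basis of $\Phi^H$ for which $y_0$ is dominant. Let
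$Q$ be the standard parabolic subgroup whose Levi factor has the simple roots
with $\alpha(y_0)\leq C$. It contains $L$. Let $x\in\ago_T$ satisfy
$\|x-y_0\|\leq C_0$. Then the roots of $N_Q$ are positive at $x$, and the roots
of $L_Q$ are bounded at $x$ independently of $y_0$. By (\ref{eq:flat}), we have
$\Omega(x/R)=\Omega(x_Q/R)$ as soon as $R$ exceeds a bound independent of
$y_0$. We apply this twice.

First take $x=y-\pr y$, where $\|y-y_0\|\leq1$. Then $x\in\ago^+_{Q_1}$ for
some $Q_1\subset Q$, so $\pr y\in\Pi^Q(g)$. Hence, on this ball,
$$\Theta_R(y)=\Omega\big((y_Q+h_Q(g))/R\big).$$
This proves (a).

Next suppose that $y_0=h_L(a)$, and take for $x$ the type $\lambda$ of $al_Q$
chosen above. Since $\AAA=F+\OO$, we have $N_Q(\AAA)=N_Q(F)N_Q(\OO)$. Since the
roots of $N_Q$ are positive at $\lambda$, we have
$t^{-\lambda}N_Q(\OO)t^\lambda\subset H(\OO)$. So $ag$ has type $\lambda$ in
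$H$. Moreover $\lambda_Q=h_Q(ag)=(y_0)_Q+h_Q(g)$. This proves (b).
\end{proof}

\pg{Proof of Theorem \ref{thm:trace}. ---} For finite $v$, the function
$\one_{\hgo(\oc_v)}$ is its own Fourier transform. Poisson summation gives
$$\sum_{\gamma\in\hgo(F)}f_\AAA(\Ad(g^{-1})\gamma)
=\sum_{\gamma\in\hgo(F)}(\hat f)_\AAA(\Ad(g^{-1})\gamma).$$
Integrate both sides against $\Omega_R$ over $H(F)\backslash H(\AAA)$, and
unfold each conjugacy class. Only finitely many classes occur, and for each of
them only finitely many double cosets $H_\gamma(\AAA)gH(\OO)$. By Lemma
\ref{lem:steiner}, each side is a polynomial in $R$ up to $o(1)$. The two
polynomials are therefore equal. Their constant terms come from $Q=H$, and they
are $\mathcal{I}(f)$ and $\mathcal{I}(\hat f)$. \qed

\section{The inversion formula}\label{sec:inversion}

\pg{Statement. ---} Let $w$ be a Coxeter element of $W^{M'}$. Its fixed space
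in $\ago_T$ is $\ago_{M'}=\ago_M$. Put
$$\sgo_0=\{Z\in\tgo(\bar k):w\,\mathrm{Frob}(Z)=Z\},\qquad
\sgo=\sgo_0\otimes_kF_\infty\subset\tgo(F_\infty^\sep).$$
This is the Lie algebra of an unramified torus $T_w$ over $F_\infty$, and it
contains $\zgo_M(F_\infty)$.

Let $\Ac$ be the set of regular $X\in\sgo$ such that $\chi_G(X)\in\cgo_G(A)$.
It meets every compact subset of $\sgo$ in a finite set. We fix an embedding
$F^\sep\subset F_\infty^\sep$, so that $\Ac\subset\xc_G(F)$. For $X\in\Ac$, the
symbols $W_X$ and $T_X$ refer to the field $F$. Since $w\in W_X$, the fixed
space of $W_X$ is $\ago_{L_X}$ for a Levi subgroup $L_X\supset M$ of $G$. Put
$$c(T_X)=c_0(T_X)\,|\ker^1(F,T_X)|\,/\,|\pi_0(\Tc^{W_X})|.$$
This positive number does not depend on the group in which $T_X$ is embedded.

Let $H\in\ec_G\cup\{G\}$. For $X\in\Ac$ with $W_X\subset W^H$, put
\begin{equation}\label{eq:defI}
I^H(X)=c(T_X)\sum_{s\in(\Tc^{W_X}\cap\,\kappa Z^0_{\Mc})/Z^0_{\Lc_X}}
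J^{H,s}_{H\cap L_X,A}(X).
\end{equation}
For every other $X\in\sgo$, put $I^H(X)=0$. The base points are taken for a
pinning of $H$ that extends a pinning of $M_H$.

\begin{theorem}\label{thm:inversion}
There is a constant $\eta\in(0,1)$ with the following property. Let
$X_0\in\sgo$ be regular. Let $X=X_0+z$, where $z\in\zgo_M(F_\infty)$ satisfies
$|\alpha(z)|\leq\eta|\alpha(X_0)|$ for all $\alpha\in\Phi$. Let
$\Lambda\subset\sgo$ be a small enough lattice, with dual lattice
$\Lambda^\perp$. Then, for all large enough $\mu\in F_\infty^\times$ and all
$H\in\ec_G\cup\{G\}$,
$$I^H(X)=\vol(\Lambda)\sum_{Y\in\mu^2X_0+\Lambda^\perp}I^H(Y)\,\psi(-(X,Y)).$$
\end{theorem}

The proof uses the following function on $\sgo$ and its Fourier transform:
$$\phi(Z)=\psi((\mu^2X_0,Z-X))\,\one_\Lambda(Z-X),\qquad
\hat\phi(Y)=\vol(\Lambda)\,\psi(-(X,Y))\,\one_{\Lambda^\perp}(Y-\mu^2X_0).$$
For $\Lambda$ small and $\mu$ large, each of the two supports consists of
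regular elements, and $\chi_H$ is injective on it.

\pg{Test functions at infinity. ---} Fix $H$ and a regular element of $\sgo$.
Representatives in $\mgo_H(F_\infty)$ of the conjugacy classes in its stable
class give finitely many embeddings $\iota:T_w\to M_H$. For every regular
$Z\in\sgo$, the elements $\iota Z\in\Cc_Z^{M_H}(F_\infty)$ then represent the
$H(F_\infty)$-orbits in $\Cc_Z^H(F_\infty)$.

Let $\rgo$ be the orthogonal complement of $\iota\sgo$ in $\hgo(F_\infty)$.
Over the finite field $k$, the quadratic space $\sgo_0$ embeds isometrically in
the larger space $\hgo(k)$, with some complement $\rgo_0$. By Witt's
cancellation theorem, $\rgo\simeq\rgo_0\otimes_kF_\infty$. So $\rgo$ contains a
lattice $\rc\simeq\rgo_0\otimes_kt^{-1}\oc_\infty$ that is self-dual for $\psi$.

Write $U_\alpha$ for the root components of $U\in\rgo$ relative to
$\iota T_w$. For $U\in\rc$, the sum
$\sum_{\alpha>0}(U_\alpha,U_{-\alpha})=(U,U)/2$ has absolute value at most
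$q^{-2}$. As $\rc$ is compact, we can choose $\eta\in(0,1)$, the same for all
$H$ and $\iota$, such that
\begin{equation}\label{eq:eta}
\Big|\sum_{\alpha>0}c_\alpha(U_\alpha,U_{-\alpha})\Big|\leq q^{-2}
\quad\text{whenever }U\in\rc\text{ and all }|c_\alpha-1|\leq\eta.
\end{equation}
This is the constant of the theorem.

\begin{lemma}\label{lem:test}
For $\Lambda$ small and then $\mu$ large, there is
$f_\iota\in C_c^\infty(\hgo(F_\infty))$ with the following properties. Its
support lies in $\Ad(H(\oc_\infty))\,\iota(\mathrm{supp}\,\phi)$. For
$Z\in\mathrm{supp}\,\phi$,
$$|D^H(Z)|^{1/2}\int_{\iota T_w(F_\infty)\backslash H(F_\infty)}
f_\iota(\Ad(g^{-1})\iota Z)\,dg=\phi(Z).$$
The same two statements hold for $\hat f_\iota$ and $\hat\phi$.
\end{lemma}

\begin{proof}
Identify $\sgo$ with $\iota\sgo$, and put $n=\dim\rgo=|\Phi^H|$. For $Z\in\sgo$
and $U\in\rgo$, define $f(Z+U)=\phi(Z)\one_\rc(\mu U)$. Then
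$$\hat f(\mu^2(Z+U))=|\mu|^{-n}\,\hat\phi(\mu^2Z)\,\one_\rc(\mu U).$$

By the inverse function theorem, every element $Z+U$ close to $X$ is
$H(\oc_\infty)$-conjugate to a unique element $\theta=\theta(Z,U)$ of $\sgo$
close to $X$, and $\theta$ is analytic. Uniformly in $Z$,
\begin{equation}\label{eq:taylor}
\theta=Z+\sum_{\alpha>0}\frac{[U_\alpha,U_{-\alpha}]}{\alpha(Z)}+O(|U|^3).
\end{equation}
Indeed, invariance under the torus excludes all other monomials of degree at
most $2$ in $U$. The coefficients are then read off in $\mathfrak{sl}_2$, from
$\sqrt{x^2+bc}=x+bc/2x+\cdots$.

Thus $(\theta,U)$ is a system of coordinates on a small neighbourhood of $X$,
in which the orbits are the sets $\theta=\mathrm{const}$. The differential of
the orbit map has determinant $\pm D^H$. So the measure $dg$ on these sets is
$c\,|D^H(X)|^{-1}dU$, where $c>0$ depends only on the Haar measures. All this
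also holds near $X_0$, and $|D^H(X_0)|=|D^H(X)|$.

Let $Z$ be close to $X$ and let $\mu U\in\rc$. By (\ref{eq:taylor}), we have
$\theta-Z\in\Lambda$ for large $\mu$, and
$$(\mu^2X_0,\theta-Z)=\sum_{\alpha>0}\frac{\alpha(X_0)}{\alpha(Z)}
(\mu U_\alpha,\mu U_{-\alpha})+O(|\mu|^{-1}).$$
By (\ref{eq:eta}), this lies in the kernel of $\psi$. So
$\phi(Z)=\phi(\theta)$. In the new coordinates we have
$f=\phi(\theta)\one_\rc(\mu U)$. The normalized orbital integral of $f$ at
$\theta$ is therefore $c'\phi(\theta)$, where
$c'=c\,|D^H(X)|^{-1/2}|\mu|^{-n}$.

Now let $Z$ be close to $X_0$ and let $\mu U\in\rc$. For large $\mu$, the points
$\mu^2(Z+U)$ cover the support of $\hat f$. By (\ref{eq:taylor}), the element
$\mu^2(\theta-Z)$ is bounded independently of $\Lambda$ and $\mu$. So it lies
in $\Lambda^\perp$ if $\Lambda$ is small. Moreover
$$(X,\mu^2(\theta-Z))=\sum_{\alpha>0}\frac{\alpha(X)}{\alpha(Z)}
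(\mu U_\alpha,\mu U_{-\alpha})+O(|\mu|^{-1})$$
lies in the kernel of $\psi$. So $\hat\phi(\mu^2Z)=\hat\phi(\mu^2\theta)$. We
have $|D^H(\mu^2\theta)|^{1/2}=|\mu|^n|D^H(X)|^{1/2}$, and this cancels the
factor $|\mu|^{-n}$ in $\hat f$. The normalized orbital integral of $\hat f$ at
$\mu^2\theta$ is therefore $c'\hat\phi(\mu^2\theta)$, with the same constant
$c'$. Take $f_\iota=f/c'$.
\end{proof}

\pg{Proof of Theorem \ref{thm:inversion}. ---} We first check that
$\inv(\iota Z)$ takes a single value $\xi_\iota$ on the union of the supports
of $\phi$ and $\hat\phi$. By \S\ref{S:stable}, we may compute it from a Kostant
point $\gamma\in\Cc_Z^{M_H}(F_\infty)$. Let $2\rho^\vee$ be the sum of the
positive coroots of $M_H$. Then $\gamma+z$ and
$\mu^2\Ad(2\rho^\vee(\mu))\gamma$ are Kostant points for $Z+z$ and $\mu^2Z$.
Thus $\inv(\iota Z)$ is unchanged by $Z\mapsto Z+z$ and by $Z\mapsto\mu^2Z$. It
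is also locally constant (\S\ref{S:constancy}), and this proves the assertion.

We apply Theorem \ref{thm:trace} to
$$f=\sum_\iota\langle\kappa,\xi_\iota\rangle^{-1}f_\iota.$$
A class that contributes to $\mathcal{I}(f)$ lies in $\Cc_Z^H(F)$ for a unique
$Z\in\Ac\cap\mathrm{supp}\,\phi$ with $W_Z\subset W^H$. It has a representative
in $\Cc_Z^{H\cap L_Z}(F)$, which is elliptic in $H\cap L_Z$. Use (H2) to replace
the sum over rational classes by a sum over adelic classes and over
$s\in\pi_0(\Tc^{W_Z})$. Insert the factor $\prod_v|D^H(Z)|_v^{1/2}=1$.

At infinity, the integrand for $\iota Z$ is supported on
$\iota T_w(F_\infty)H(\oc_\infty)$. Since
$\iota T_w\subset M_H\subset H\cap L_Z$, this place has no effect on the
weight. The contribution of $Z$ is therefore
$$c(T_Z)\,\phi(Z)\sum_{s\in\pi_0(\Tc^{W_Z})}
\Big(\sum_\iota\langle s\kappa^{-1},\xi_\iota\rangle\Big)
J^{H,s}_{H\cap L_Z,A}(Z).$$
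By (H1), the $\xi_\iota$ form the annihilator of $Z_{\Hc}$ in the dual of
$\pi_0(\Tc^w)=\Tc^w/Z^0_{\Mc}$. So the inner sum equals the number of the
$\iota$ if $s\in\kappa Z_{\Hc}Z^0_{\Mc}$, and it is zero otherwise. Again by
(H1), the last factor is unchanged when $s$ is multiplied by an element of
$Z_{\Hc}$. It follows that
$$\mathcal{I}(f)=N\sum_Z\phi(Z)\,I^H(Z),\qquad
N=|\{\iota\}|\cdot[Z_{\Hc}Z^0_{\Mc}:Z^0_{\Mc}].$$
In the same way $\mathcal{I}(\hat f)=N\sum_Y\hat\phi(Y)I^H(Y)$. For $\Lambda$
small, $X+\Lambda$ contains no point of $\Ac$ other than $X$, and $\phi(X)=1$.
The equality $\mathcal{I}(f)=\mathcal{I}(\hat f)$ is then the required formula.
\qed

\section{End of the proof of the weighted fundamental lemma}\label{sec:end}

\pg{} We prove Theorem \ref{thm:main} by induction on the corank
$r=\dim\ago_M^G$, for all groups and all finite fields at once. The case $r=0$
is Theorem \ref{thm:ngo}. Let $r\geq1$. If $M'=M$, the theorem is the
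definition (\ref{eq:defS}), so we assume $M'\neq M$. By Lemmas \ref{lem:der}
and \ref{lem:field}, we may also assume that $G$ is semisimple and that
$q>|\Phi|$.

For $X\in\sgo$, define the \emph{global defect} by
$$\nu(X)=\delta\big(H\mapsto I^H(X)\big).$$
It is a fixed linear combination of the $I^H(X)$. Hence \emph{$\nu$ satisfies
the formula of Theorem \ref{thm:inversion}}.

\pg{The support of the global defect. ---}

\begin{proposition}\label{prop:support}
If $Y\in\Ac$ and $L_Y\neq M$, then $\nu(Y)=0$.
\end{proposition}

\begin{proof}
Put $L=L_Y$. Define a function $\sigma_Y$ on all groups as follows. It is zero
at $H$ unless $H$ is semisimple and $W_Y\subset W^H$. On these groups, it is
the solution of the triangular system
\begin{equation}\label{eq:sigmaY}
J^{H,1}_{H\cap L,A}(Y)=\sum_{s\in Z^0_{\Lc}}\sigma_Y(H_s).
\end{equation}
Let $H\in\ec_G\cup\{G\}$ and $s_0\in\kappa Z^0_{\Mc}$. We claim that the term of
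the sum (\ref{eq:defI}) indexed by the coset $s_0Z^0_{\Lc}$ equals
\begin{equation}\label{eq:coset}
\sum_{s\in s_0Z^0_{\Lc}}\sigma_Y(H_s),
\end{equation}
where an absent term counts as zero. Summing over the cosets then gives
$I^H(Y)=c(T_Y)\sum_{s\in\kappa Z^0_{\Mc}}\sigma_Y(H_s)$. This has the form
(\ref{eq:stab}), so $\nu(Y)=0$.

\emph{Suppose first that $W_Y\not\subset W^{H_{s_0}}$.} The group
$W^{H_s}\cap W^L$ is the same for all $s$ in the coset, and $W_Y\subset W^L$.
So (\ref{eq:coset}) is zero. If the term is present in (\ref{eq:defI}), then
$\rho_{s_0}\circ\pi_Y$ is a non-trivial homomorphism on the Galois group of
$F$. It is trivial on the decomposition group at $\infty$, because
$w\in W^{M'}\subset W^{H_{s_0}}$. The projective line has no non-trivial
connected \'etale covering that splits at $\infty$. So this homomorphism
ramifies at a finite place $v$.

Conjugation by $a\in T_{\mathrm{ad}}(\oc_v)$ preserves $\hgo(\oc_v)$, the
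measures and the weights. It follows that the term is equal to its product with
$\omega(a)$. By Lemma \ref{lem:omega}, the term is zero.

\emph{Suppose next that $W_Y\subset W^{H_{s_0}}$.} Then
$W_Y\subset W^{(H\cap L)_{s_0}}\subset W^{H\cap L}\subset W^L$, and all these
groups have fixed space $\ago_L$. So $(H,H\cap L,s_0)$ satisfies the hypotheses
of Theorem \ref{thm:main}, with corank $\dim\ago_L<r$. By induction, the local
functions $\JJ_v(Y)$ attached to this triple are stabilizing. By
(\ref{eq:splitting}) and Proposition \ref{prop:algebra}, so is their product.
There is thus a function $\sigma$, supported on semisimple groups, such that
$$J^{H_1,s_0}_{H_1\cap L,A}(Y)=\sum_{s\in s_0Z^0_{\Lc}}\sigma((H_1)_s)$$
for $H_1=H$ and for every semisimple $H_1\subset H$ with
$H_1\cap L=(H\cap L)_{s_0}$. For the latter groups, the coset $s_0Z^0_{\Lc}$
meets $Z_{\Hc_1}$, so these equations are the same as (\ref{eq:sigmaY}). Hence
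$\sigma=\sigma_Y$ on these groups. The equation for $H_1=H$ is then the claim.
\end{proof}

\begin{corollary}\label{cor:periodic}
Let $X_0\in\Ac$. Let $z\in\zgo_M(A)$ satisfy
$|\alpha(z)|_\infty\leq\eta|\alpha(X_0)|_\infty$ for all $\alpha\in\Phi$. Then
$\nu(X_0+z)=\nu(X_0)$.
\end{corollary}

\begin{proof}
Apply the inversion formula for $\nu$ to $X_0$ and to $X_0+z$, with the same
$\Lambda$ and $\mu$. By Proposition \ref{prop:support}, only points $Y\in\Ac$
with $W_Y\subset W^M$ contribute. For such a point, $(z,Y)$ is Galois invariant
and integral over $A$. So it lies in $A$, and $\psi((z,Y))=1$. The two sums
agree term by term.
\end{proof}

\pg{From global to local. ---} Identify $K$ with the completion of $F$ at the
place $v_0$ given by $t=0$. Let $a_0\in\cgo_{M'}(K)$ be the characteristic at
which we want to prove the theorem. We may assume that it is integral, since
otherwise all the integrals vanish.

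As $q>|\Phi|$, there is $\zeta\in\zgo_M(k)$ such that $\alpha(\zeta)\neq0$ for
all $\alpha\notin\Phi^M$. For these roots, put
$\ell_\alpha=\alpha/\alpha(\zeta)$, so that
$$\alpha(X+u\zeta)=\alpha(\zeta)\,(\ell_\alpha(X)+u).$$
By \S\ref{S:groups}, the linear forms $\ell_\alpha$ and $\ell_\beta$ are
distinct when $\alpha\neq\pm\beta$. Let $\sgo'$ be the set of regular
$X\in\sgo$ such that $\ell_\alpha(X)\neq\ell_\beta(X)$ for all such pairs.

The set $\chi_{M'}(\sgo')$ is open and non-empty in the affine space
$\cgo_{M'}(F_\infty)$. It is stable under $F_\infty^\times$, which acts with
positive weights, so it contains arbitrarily large balls. It therefore meets
every congruence class in $\cgo_{M'}(A)$. Choose $X\in\sgo'$ such that
$\chi_{M'}(X)$ lies in $\cgo_{M'}(A)$ and is close to $a_0$ at $v_0$. By
\S\ref{S:constancy}, it suffices to prove that $\delta(\JJ_{v_0}(X))=0$.

Consider the $u\in A$ for which $X_u=X+u\zeta$ is regular. We have
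$X_u\in\Ac$, $T_{X_u}=T_X$ and $L_{X_u}=M$. The sum (\ref{eq:defI}) has a single
term, so $\nu(X_u)=c(T_X)\,\delta(\JJ_A(X_u))$. By induction, each $\JJ_v(X_u)$
is stabilizing at every $L\neq G$. In particular
$$o_v:=\JJ_v(X_u)(M)=\JJ_v(X_u)(M').$$
This number does not depend on $u$, because $u\zeta$ is integral and central in
$\mgo'$. It is positive, because there is an integral Kostant point, and it
equals $1$ for almost all $v$. Put $\epsilon_v(u)=\delta(\JJ_v(X_u))/o_v$.
Formula (\ref{eq:splitting}) and Corollary \ref{cor:leibniz} give
\begin{equation}\label{eq:sum}
\nu(X_u)=c(T_X)\Big(\prod_{v\neq\infty}o_v\Big)
\sum_{v\neq\infty}\epsilon_v(u).
\end{equation}

Let $\Sigma$ be a finite set of finite places that contains $v_0$. We choose it
so that, outside $\Sigma$, the $\alpha(X)$ for $\alpha\in\Phi^M$ and the
differences $\ell_\alpha(X)-\ell_\beta(X)$ for $\alpha\neq\pm\beta$ are units.
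At a finite place $v\notin\Sigma$, assertion 2 of Lemma \ref{lem:local} applies
to every $X_u$. So $\epsilon_v(u)=0$ for all $u$.

As $q>|\Phi|$, there is $u_0\in k$ such that all the $\ell_\alpha(X)+u_0$ are
units at $v_0$. Choose $b\in A$ congruent to $u_0$ modulo $t$ and very close to
$0$ at the other places of $\Sigma$. Then let $u$ be a high power of the
product of the monic primes in $\Sigma$. We have the following.
\begin{itemize}
\item By local constancy, $\epsilon_{v_0}(u)=\epsilon_{v_0}(0)$, and
$\epsilon_v(u)=\epsilon_v(u+b)$ for the other $v\in\Sigma$.
\item By assertion 1 of Lemma \ref{lem:local}, $\epsilon_{v_0}(u+b)=0$, since
$r\geq1$.
\item Since $|u|_\infty$ is large, Corollary \ref{cor:periodic} applies to
$X_u$ and $z=b\zeta$. So $\nu(X_u)=\nu(X_{u+b})$.
\end{itemize}
Comparing (\ref{eq:sum}) for $u$ and for $u+b$, we obtain
$\epsilon_{v_0}(0)=0$. This completes the induction and proves Theorem
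\ref{thm:main}. \qed

\begin{thebibliography}{99}

\bibitem{A1} J.~Arthur, The characters of discrete series as orbital
integrals, \emph{Invent. Math.} 32 (1976).

\bibitem{A2} J.~Arthur, The invariant trace formula. I. Local theory,
\emph{J. Amer. Math. Soc.} 1 (1988).

\bibitem{A3} J.~Arthur, A stable trace formula. I. General expansions,
\emph{J. Inst. Math. Jussieu} 1 (2002).

\bibitem{A4} J.~Arthur, A stable trace formula. III. Proof of the main
theorems, \emph{Ann. of Math.} 158 (2003).

\bibitem{BP} R.~Beuzart-Plessis, A new proof of the Jacquet--Rallis
fundamental lemma, \emph{Duke Math. J.} 170 (2021).

\bibitem{BT} F.~Bruhat and J.~Tits, Groupes alg\'ebriques sur un corps local.
Chapitre III, \emph{J. Fac. Sci. Univ. Tokyo} 34 (1987).

\bibitem{Ch} P.-H.~Chaudouard, La formule des traces pour les alg\`ebres de
Lie, \emph{Math. Ann.} 322 (2002).

\bibitem{CL1} P.-H.~Chaudouard and G.~Laumon, Le lemme fondamental
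pond\'er\'e. I. Constructions g\'eom\'etriques, \emph{Compos. Math.} 146
(2010); arXiv:0902.2684.

\bibitem{CL2} P.-H.~Chaudouard and G.~Laumon, Le lemme fondamental
pond\'er\'e. II. \'Enonc\'es cohomologiques, \emph{Ann. of Math.} 176 (2012);
arXiv:0912.4512.

\bibitem{Dw} B.~Dwork, On the rationality of the zeta function of an algebraic
variety, \emph{Amer. J. Math.} 82 (1960).

\bibitem{GP} L.~Gratien and X.~Pig\'e, The weighted fundamental lemma via
$p$-adic integration, arXiv:2612.33495.

\bibitem{GWZ} M.~Groechenig, D.~Wyss and P.~Ziegler, Geometric stabilisation
via $p$-adic integration, \emph{J. Amer. Math. Soc.} 33 (2020).

\bibitem{HD} C.~Halleck-Dub\'e, The weighted fundamental lemma for non-split
groups, arXiv:2611.26750.

\bibitem{H1} G.~Harder, Halbeinfache Gruppenschemata \"uber vollst\"andigen
Kurven, \emph{Invent. Math.} 6 (1968).

\bibitem{H2} G.~Harder, \"Uber die Galoiskohomologie halbeinfacher
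algebraischer Gruppen. III, \emph{J. reine angew. Math.} 274/275 (1975).

\bibitem{KV} D.~Kazhdan and Y.~Varshavsky, On endoscopic transfer of
Deligne--Lusztig functions, \emph{Duke Math. J.} 161 (2012).

\bibitem{K1} R.~Kottwitz, Stable trace formula: elliptic singular terms,
\emph{Math. Ann.} 275 (1986).

\bibitem{K2} R.~Kottwitz, Transfer factors for Lie algebras,
\emph{Represent. Theory} 3 (1999).

\bibitem{Mi} J.~S.~Milne, \emph{Arithmetic duality theorems}, Academic Press,
1986.

\bibitem{Ngo} B.~C.~Ng\^o, Le lemme fondamental pour les alg\`ebres de Lie,
\emph{Publ. Math. IH\'ES} 111 (2010); arXiv:0801.0446.

\bibitem{Ri} S.~Riche, Kostant section, universal centralizer, and a modular
derived Satake equivalence, \emph{Math. Z.} 286 (2017); arXiv:1411.3112.

\bibitem{SS} T.~A.~Springer and R.~Steinberg, Conjugacy classes, in
\emph{Lecture Notes in Math.} 131, Springer, 1970.

\bibitem{W} J.-L.~Waldspurger, Le lemme fondamental implique le transfert,
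\emph{Compos. Math.} 105 (1997).

\bibitem{Yu} H.~Yu, A coarse geometric expansion of a variant of Arthur's
truncated traces and some applications, arXiv:2109.10245.

\end{thebibliography}

\end{document}
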